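# Macpherson's theorem in higher rank: the structure of totally disconnected Gelfand pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every compactly generated totally disconnected locally compact group admitting a Gelfand pair acts properly and cocompactly on a product of a Euclidean space, biregular trees and Bruhat–Tits buildings. In particular, a connected locally finite graph in which any two vertices can be exchanged by an automorphism is quasi-isometric to such a product. No assumption is made on ends, curvature or linearity.

## 1. Introduction

Macpherson [13] proved that every connected infinite locally finite distance-transitive graph is a tree of complete graphs. Möller [15] obtained the same conclusion for 2-distance-transitive graphs with more than one end. Hamann and Pott [12] removed local finiteness from Möller's theorem. These results rest on finite cuts, and so do not reach highly symmetric one-ended graphs such as Euclidean lattices and affine buildings.

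A natural class includes both kinds of example. Let $G$ act vertex-transitively on a locally finite graph. Each orbit of $G$ on ordered pairs of vertices has an adjacency operator. Call the action *commutative* if these operators commute. This holds if any two vertices can be exchanged, and hence for distance-transitive graphs. For closed $G$ it says that $G$ and a vertex stabiliser $K$ form a *Gelfand pair*: the convolution algebra of compactly supported continuous bi-$K$-invariant functions is commutative.

**Previous results.** Monod [16] proved that every Gelfand pair has a decomposition $G=KP$ with $P$ amenable. Outside Lie groups, classification results were known under additional hypotheses:

- for groups acting on Euclidean buildings, by Caprace and Ciobotaru [5];
- for cocompact isometry groups of proper geodesically complete CAT(0) spaces, by Monod [16], using Caprace–Monod [7];
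- for hyperbolic groups, by [16] and Caprace–Cornulier–Monod–Tessera [6];
- for discrete groups, by Monod [17].

The recent paper [17] discusses the prospect of a general classification, and identifies non-discrete totally disconnected groups as the main difficulty. We determine their structure.

Write *tdlc* for totally disconnected locally compact. An action on a building is *strongly transitive* if it is transitive on pairs consisting of an apartment and a chamber in it.

**Theorem A.** *Let $(G,K)$ be a Gelfand pair, with $G$ a compactly generated tdlc group. Then $G$ acts continuously, properly and cocompactly by isometries on a product*
$$\mathbb R^n\times X_1\times\dots\times X_m\qquad(n,m\ge0).$$
*Each $X_i$ is a thick locally finite biregular tree, or an irreducible locally finite Bruhat–Tits building of dimension at least 2.*

*Moreover, $G$ has an open normal subgroup, with quotient virtually $\mathbb Z^n$, that acts trivially on $\mathbb R^n$ and acts properly, type-preservingly and strongly transitively on $X_1\times\dots\times X_m$.*

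Every such product occurs: take products of the classical Gelfand pairs given by $\mathbb Z^n$, automorphism groups of trees, and simple algebraic groups over local fields. An arbitrary tdlc Gelfand pair is a directed union of compactly generated open ones, each described by Theorem A.

**Corollary B.** *Let $\Gamma$ be a connected locally finite graph with a commutative action of a group $G$. Then $\Gamma$ is equivariantly quasi-isometric to a product as in Theorem A. If this product has dimension $\rho$, the number of $G$-orbits on pairs at distance at most $t$ is $\Theta(t^\rho)$.*

An infinite distance-transitive graph has $\rho=1$. It therefore has more than one end, and [12] or [15] recovers Macpherson's theorem. The one-ended graphs in Corollary B are those with $\rho\ge2$.

**Corollary C.** *Let $G$ be as in Theorem A.*

1. *$G$ is compactly presented.*
2. *If $G$ is amenable, it has a compact open normal subgroup with virtually abelian quotient.*
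3. *If $G$ is non-compact and topologically simple, it is either a closed group of tree automorphisms that is 2-transitive on the ends, or the group $\mathbf G(k)^+$ modulo its centre, for a simple algebraic group $\mathbf G$ over a non-archimedean local field $k$.*

We do not classify the boundary-2-transitive tree groups themselves, nor list the possible subgroups $K$.

### The property that we use

Call $(G,K)$ *admissible* if $G$ is a compactly generated tdlc group, $K$ is a compact open subgroup, and for every $h\in G$ there is a compact set $\Omega_h$ such that
$$hx\in Kx\Omega_h\qquad\text{for all }x\in G.\tag{$*$}$$

In a tdlc Gelfand pair we may enlarge $K$ to a compact open subgroup. Commutativity gives $KhKxK=KxKhK$, so $(*)$ holds with $\Omega_h=KhK$. **We prove Theorem A for all admissible pairs.**

Section 3 shows that $(*)$ makes all parabolic subgroups cocompact and passes to Levi subgroups. Section 4 finds an analogue of a maximal split torus. Sections 5 and 6 construct a Weyl group and a spherical building. Section 7 produces the affine building.

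## 2. Tools

Dividing by the compact kernel of the action on $G/K$, we assume that $G$ is second countable. *Bounded* means relatively compact. A *character* is a continuous homomorphism to $\mathbb R$.

For $g\in G$ put
$$P_g=\{x:\ (g^nxg^{-n})_{n\ge0}\text{ is bounded}\},\qquad U_g=\{x:\ g^nxg^{-n}\to1\},\qquad L_g=P_g\cap P_{g^{-1}}.$$
The *scale* $s(g)$ is the minimum of $[V:V\cap g^{-1}Vg]$ over compact open subgroups $V$. A minimising $V$ is *tidy* for $g$, and is then tidy for $g^{-1}$. The first two facts below are from [20, 21, 2].

**(W1)** The subgroups $P_g$ and $L_g$ are closed, and $U_g$ is normal in $P_g$. If $g$ normalises a closed subgroup $H$, then $H\cap P_g=(H\cap U_g)(H\cap L_g)$.

**(W2)** Let $V$ be tidy for $g$, and put $V_-=V\cap P_g$, $V_+=V\cap P_{g^{-1}}$ and $V_0=V\cap L_g$. Then
$$V_-=\bigcap_{n\ge0}g^{-n}Vg^n,\qquad V=V_+V_-=V_-V_+,\qquad s(g^{-1})=[V_-:gV_-g^{-1}].$$
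The group $V_{--}=\bigcup_{n\ge0}g^{-n}V_-g^n$ is closed and equals $U_gV_0$. The symmetric statements hold for $V_+$ and $V_{++}=\bigcup_{n\ge0}g^nV_+g^{-n}$.

Consequently $V_{--}\cap L_g=V_{++}\cap L_g=V_0$, and $\overline{U_g}\cap L_g\le V_0$. Also $g$ normalises $V_0$, and conjugation by $g$ has finite orbits on $L_g/V_0$. Hence compact subsets of $L_g$ have bounded orbits under conjugation by $\langle g\rangle$.

**(W3)** [18, §4; 22, §6]. Let $L\le G$ have a compact normal subgroup $M$ with $L/M\cong\mathbb Z^r$. Then some $V$ is tidy for all elements of $L$. There are finitely many non-zero homomorphisms $\rho_j:L/M\to\mathbb Z$ and numbers $t_j>0$ with
$$\log s(a)=\sum_jt_j\max(\rho_j(a),0)\qquad(a\in L).$$

We also use three results on trees and buildings.

**(B1)** [6, Theorem D]. A non-amenable hyperbolic tdlc group with a closed cocompact amenable subgroup acts continuously, properly and cocompactly on a locally finite tree, 2-transitively on its ends. The tree may be taken thick and biregular.

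**(B2)** [11, Theorem 1.1; 19, Chapters 26–28]. Let $\Delta$ be an infinite irreducible Moufang spherical building of rank at least 2. Suppose that its vertex sets carry compact totally disconnected Hausdorff topologies, and that the set of chambers is closed in their product. Then $\Delta$, with this topology, is the building at infinity of a locally finite Bruhat–Tits building $X$. Every automorphism of $\Delta$ comes from a unique automorphism of $X$. The root groups generate a closed normal strongly transitive subgroup of $\operatorname{Aut}X$, of the form $\mathbf G(k)^+$ modulo its centre.

**(B3)** [4, Lemma 3.1.1]. A closed type-preserving group of automorphisms of a thick locally finite tree that is 2-transitive on the ends is strongly transitive.

## 3. Parabolic subgroups are cocompact

Fix $g\in G$ and a tidy subgroup $V$. In this section write $P=P_g$, $P^-=P_{g^{-1}}$ and $L=L_g$. Let $J$ be the largest normal subgroup of $L$ contained in $V_0$. It contains $U_{g^{\pm1}}\cap L$. By (W1), the quotient map $L\to L/J$ extends to homomorphisms
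$$\pi:P\to L/J,\qquad \pi^-:P^-\to L/J$$
that kill $U_g$ and $U_{g^{-1}}$ respectively. They send the open subgroups $V_-$ and $V_+$ onto $V_0/J$, so they send compact sets to bounded sets.

Fix a non-principal ultrafilter $\omega$ on $\mathbb N$ containing the set of factorials. Limits in this section are taken along $\omega$, and assertions about $n$ are meant for $\omega$-almost all $n$.

**Lemma 3.1.** *If $y_n\to y$ and $z_n:=g^ny_ng^{-n}\to z$, then $y\in P$, $z\in P^-$ and $\pi(y)=\pi^-(z)$.*

*Proof.* The pairs $(y,z)$ arising in this way form a subgroup $\mathcal R$ of $G\times G$. Its first projection $Q$ contains $P$.

(a) *If $(y,z)\in\mathcal R$ and $y\in V$, then $y\in V_-$ and $z\in V_{++}V_-$.*

Write $y_n=a_nb_n$ with $a_n\in V_+$ and $b_n\in V_-$. Since $g^nb_ng^{-n}\in V_-$, the elements $g^na_ng^{-n}$ lie in the compact set $zV\cap V_{++}$. This set lies in $g^cV_+g^{-c}$ for some $c$. Thus $a_n\in g^{c-n}V_+g^{n-c}$, so $\lim a_n\in V_0$. Both assertions follow.

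In particular $Q\cap V=V_-$.

(b) *$Q=P$.*

Let $(y,z)\in\mathcal R$. To prove $y\in P$, we may multiply $y$ on either side by elements of $V_0$.

Write $z=z_na_nb_n$ with $a_n\in V_+$ and $b_n\in V_-$, and replace $y_n$ by $y_ng^{-n}a_ng^n$. This changes $y$ by an element of $V_0$ and arranges that $z_n\in zV_-$.

Since $y_n\in Vy\subseteq V_+Q$, we get $z\in g^nV_+Q\subseteq V_{++}Q$. Write $z=uq$ with $u\in V_{++}$ and $q\in Q$. Replace $y_n$ by $g^{-n}u^{-1}g^ny_n$, which again changes $y$ by an element of $V_0$.

Now $z_n\in qV_-\subseteq Q$. Hence $y_n\in Q\cap yV=yV_-$, and so $g^nyg^{-n}\in qV_-$ for infinitely many $n$. Because $gV_-g^{-1}\le V_-$, the rule $wV_-\mapsto gwg^{-1}V_-$ defines a self-map of $Q/V_-$. The forward orbit of $yV_-$ visits $qV_-$ twice, so it is finite. Thus $y\in P$.

By symmetry, the second projection of $\mathcal R$ is $P^-$.

(c) *The projections to $L/J$ agree.*

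For $l\in L$ put $\theta(l)=\lim g^nlg^{-n}\in L$. Any given coset in $L/V_0$ is fixed under conjugation by $g^{k!}$ for large $k$. So $\theta(l)$ and $l$ act in the same way on $L/V_0$, that is, $\theta(l)\in lJ$.

The group $\mathcal R$ contains $U_g\times1$, $1\times U_{g^{-1}}$ and all pairs $(l,\theta(l))$. It therefore suffices to show that the group $\{w\in L:(1,w)\in\mathcal R\}$ lies in $J$.

By (a), such a $w$ equals $ab$ with $a\in V_{++}$ and $b\in V_-$. Then $b\in V_-\cap P^-=V_0$, so $w\in V_{++}\cap L=V_0$. The group in question is normalised by $\theta(L)$, and $\theta(L)J=L$. It thus lies in every $L$-conjugate of $V_0$. ∎

Say that $(G,K)$ has *degree at most $d$* if $G/K$ carries a connected invariant graph of valency at most $d$. Every admissible pair has finite degree. In that case $G$ is generated by $K$ and $d$ elements, so $\dim\operatorname{Hom}(G,\mathbb R)\le d$.

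**Proposition 3.2.** *Let $(G,K)$ be admissible of degree at most $d$, and let $g\in G$. Then:*

1. *$G=KP_g$;*
2. *$(L_g,K_g)$ is admissible of degree at most $d$, for some $K_g$;*
3. *restriction of characters from $G$ to $L_g$ is injective.*

*Proof.* Let $h\in G$ and $x\in L$. By $(*)$ we can write $hxg^{-n}=k_nxg^{-n}c_n$ with $k_n\in K$ and $c_n\in\Omega_h$. Let $k$ and $c$ be the limits. Apply Lemma 3.1 to $y_n=x^{-1}k_n^{-1}hx$. It gives
$$k^{-1}h\in P,\qquad c\in\Omega_h\cap P^-,\qquad \pi(x^{-1}k^{-1}hx)=\pi^-(c).$$
The first assertion proves (1). Characters vanish on $K$ and $U_g$, so (3) follows.

Let $K_g\le L$ be the preimage of $\pi(K\cap P)$. It is bounded and contains $K\cap L$, so it is compact and open. If $h\in L$, then $k\in K\cap P$. The last equation then gives $hx\in K_gx\Omega'_h$, where $\Omega'_h$ is the closure of the preimage in $L$ of $\pi^-(\Omega_h\cap P^-)$. This is $(*)$ for $L$.

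Finally, $P$ is transitive on the graph $G/K$. The quotient graph by $\ker\pi$ is a connected $L$-invariant graph on $L/K_g$ of valency at most $d$. ∎

## 4. A minimal Levi subgroup

An element $h$ of a compactly generated group is *undistorted* if the word length of $h^n$ grows linearly. The next lemma uses minimal eigenfunctions, in the manner of Furstenberg and Guivarc'h.

**Lemma 4.1.** *If $(G,K)$ is admissible and $G$ is non-compact, then $G$ has an undistorted element.*

*Proof.* Take a connected locally finite invariant graph on $G/K$, with base vertex $o=K$ and adjacency operator $\mathsf A$. Let $\lambda$ exceed the valency, and put $\mathcal G=\sum_{k\ge0}\lambda^{-k}\mathsf A^k$.

By Martin boundary theory [23, §24], there is a minimal positive solution $f$ of $\mathsf Af=\lambda f$, of the form
$$f(v)=\lim_n\mathcal G(v,x_no)/\mathcal G(o,x_no).$$
Minimal means that every positive solution bounded by a multiple of $f$ is proportional to $f$. The function $f$ is not constant, so we can choose $h$ with $t:=f(h^{-1}o)\ne1$.

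By $(*)$ there are $k_n\in K$ such that $y_n=k_n^{-1}h$ moves $x_no$ a bounded distance. Hence there is a constant $c$ with
$$\mathcal G(y_n^{-1}v,x_no)=\mathcal G(v,y_nx_no)\le c\,\mathcal G(v,x_no)$$
for all $v$ and $n$. A limit point $y\in Kh$ of $(y_n)$ satisfies $f\circ y^{-1}\le cf$. By minimality $f\circ y^{-1}=tf$. Since $\log f$ is Lipschitz, $y$ is undistorted. ∎

The next proof is a variant of Monod's argument in [16].

**Lemma 4.2.** *If $(G,K)$ is admissible and every element of $G$ normalises a compact open subgroup, then $G$ is amenable.*

*Proof.* It suffices to show that every minimal strongly proximal compact $G$-space $Z$ is a point [10]. Let $\mu_0$ be a $K$-invariant probability measure on $Z$. Let $\mu$ be a convex combination, with positive coefficients, of its countably many translates.

There is a net $(x_j)$ with $x_j\mu\to\delta_z$ for some $z$. Then $x_jc\mu_0\to\delta_z$ for every $c\in G$. Given $h$, write $hx_j=k_jx_jc_j$ by $(*)$. Pass to a subnet on which $c_jK$ is constant and $k_j\to k$. Applying both sides to $\mu_0$ gives $hz=kz$.

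Thus $Gz=Kz$ is closed, and $Z=G/G_z$. The hypothesis makes every closed subgroup of $G$ unimodular. So $Z$ has an invariant probability measure, and strong proximality forces $Z$ to be a point. ∎

**Lemma 4.3.** *Let $G$ be amenable and compactly generated. If $h$ is undistorted and $L_h=G$, then some character of $G$ is non-zero at $h$.*

*Proof.* By (W2), $h$ normalises a compact open subgroup $V$ and a compact symmetric bi-$V$-invariant generating set. On the corresponding graph $G/V$, the map $T(xV)=xhV$ is an automorphism commuting with $G$. Put $o=V$ and $\tau=\lim d(o,T^no)/n>0$.

Let $\mathcal F$ be the compact convex set of 1-Lipschitz functions $f$, modulo constants, with $f\circ T=f+\tau$. It contains
$$v\mapsto\inf_{n\in\mathbb Z}\big(d(v,T^no)+n\tau\big),$$
which is finite because $d(o,T^no)\ge|n|\tau$. By amenability $G$ fixes some $f\in\mathcal F$. Then $x\mapsto f(xo)-f(o)$ is a character with value $\tau$ at $h$. ∎

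From now on $(G,K)$ is admissible of degree at most $d$. A *Levi subgroup* is a subgroup
$$H=L_{g_1}\cap\dots\cap L_{g_k}\quad\text{with all }g_i\in H.$$
Iterating Proposition 3.2 shows that $H$, with a suitable compact open subgroup, is admissible of degree at most $d$.

**Lemma 4.4.** *If $H$ is a Levi subgroup and $h\in H$, then $H\cap L_h$ is a Levi subgroup.*

*Proof.* For each $g=g_i$ it suffices to find $g'\in H\cap L_h$ with $L_{g'}=L_g$.

Let $\alpha$ be conjugation by $g$ on $H$. It preserves a compact open subgroup $O$ of $H$ and has finite orbits on $H/O$. Let $V\le H$ be tidy for $h$ in $H$. Multiplying a tidy subgroup by a compact normal subgroup keeps it tidy, so we may assume that $V$ contains the kernel of the action on $H/O$.

By compactness, $V$ contains the pointwise stabiliser $V_1$ of a finite set $F\subseteq H/O$. Choose $m\ge1$ such that $\alpha^m$ fixes the finite set $VF\cup hF$ pointwise. Then $\alpha^m(V_1)=V_1$, and $\alpha^m(w)\in wV_1$ for $w\in V\cup\{h\}$. Hence $\alpha^m(V)=V$ and $\alpha^m(h)\in hV$.

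We claim that some $v\in V$ satisfies $\alpha^m(h^j)\in vh^jV$ for all $j\in\mathbb Z$; compare [8, §4]. Suppose that $v$ works on an interval $[-k,j]$ containing $0$. Since $VhV=V_-hV$, there is $b\in V_-$ with
$$\alpha^m(h^{j+1})\in v(h^jbh^{-j})h^{j+1}V.$$
The element $h^jbh^{-j}$ fixes every coset $h^iV$ with $i\le j$. So $vh^jbh^{-j}$ works on $[-k,j+1]$. We extend to the left in the same way using $V_+$. Compactness proves the claim.

Put $g'=v^{-1}g^m$. Then $h^{-j}g'h^j\in Vg^m$ for all $j$, so $g'\in L_h$. Also $g'^n\in Vg^{mn}$ for all $n$, so $L_{g'}=L_g$. ∎

**Proposition 4.5.** *There is a closed subgroup $L\le G$ with a compact open normal subgroup $M$ such that*
$$L/M\cong\mathbb Z^r\qquad\text{and}\qquad L=\bigcap_{a\in L}L_a.$$

*Proof.* Choose a Levi subgroup $L$ for which $r=\dim\operatorname{Hom}(L,\mathbb R)\le d$ is maximal. By Lemma 4.4 and Proposition 3.2(3), for each $h\in L$, every character of $L\cap L_h$ extends to $L$.

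*Step 1: every $h\in L$ normalises a compact open subgroup of $L$.*

Put $P=L\cap P_h$. A character of $P$ is determined by its restriction to $L\cap L_h$, so it extends to $L$. In particular, the ratio of the modular functions of $P$ and $L$ extends to $L$. By Weil's criterion, $L/P$ has a relatively invariant Radon measure. Since $L/P$ is compact, this measure is invariant.

Let $V$ be tidy for $h$ in $L$, and let $\xi$ be the base point of $L/P$. The compact open set $V\xi=V_+\xi$ contains its translate by $h^{-1}$. The two sets have the same measure, so they are equal. The stabiliser of $\xi$ in $V_+$ is $V_0\le h^{-1}V_+h$, and therefore $h^{-1}V_+h=V_+$. Similarly $h$ normalises $V_-$, and hence $V$.

It follows that $L\cap L_h=L\cap P_h$ is open and cocompact in $L$, so it has finite index. By Lemma 4.2, $L$ is amenable.

*Step 2: the common kernel of the characters.*

Choose $g_1,\dots,g_r\in L$ whose images form a basis of $\operatorname{Hom}(L,\mathbb R)^*$. Pass successively to Levi subgroups of finite index, replacing the $g_i$ by powers. We may then assume $L\le L_{g_i}$ for all $i$.

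Let $M$ be the common kernel of the characters of $L$. It is open, and $L/M\cong\mathbb Z^r$. We show that $M$ is compactly generated and undistorted in $L$.

For $\mathbf n\in\mathbb Z^r$ put $t_{\mathbf n}=g_1^{n_1}\cdots g_r^{n_r}$. These elements form a transversal for $M$ in a subgroup $L^*$ of finite index in $L$. The conjugates of a compact set by all the $t_{\mathbf n}$ form a bounded set. By induction on $r$, for fixed $\mathbf e$ the elements $t_{\mathbf n}t_{\mathbf n+\mathbf e}^{-1}$ also form a bounded set.

Let $x$ range over a compact symmetric generating set of $L^*$, with $x\in Mt_{\mathbf e}$. The Schreier generators
$$t_{\mathbf n}xt_{\mathbf n+\mathbf e}^{-1}=(t_{\mathbf n}xt_{\mathbf n}^{-1})(t_{\mathbf n}t_{\mathbf n+\mathbf e}^{-1})$$
then lie in one compact subset of $M$. An element of $M$ of length $k$ in $L^*$ is a product of $k$ of them, as required.

*Step 3: $M$ is compact.*

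The group $M$ contains every compact subgroup of $L$, so it inherits $(*)$. If $M$ were non-compact, Lemma 4.1 would give $h\in M$ undistorted in $M$, and hence in $L$. Lemma 4.3 would give a character of $L\cap L_h$ that is non-zero at $h$. This character extends to $L$, contradicting $h\in M$.

Since $M$ is compact and $L/M$ is abelian, $L\le L_a$ for all $a\in L$. As $L$ is a Levi subgroup, it equals the intersection of these groups. ∎

## 5. Walls and reflections

Fix $L$ and $M$ as in Proposition 4.5. Put $E=(L/M)\otimes\mathbb R$, and write $\bar a\in E$ for the image of $a\in L$. The groups $P_a$ and $L_a$ depend only on the ray through $\bar a$.

Fix $V$ as in (W3). The group $M$ normalises $V$, since its elements have scale 1. Replacing $V$ by $VM$, we have $V\cap L=M$.

The hyperplanes $\ker\rho_j$ are the *walls*. They divide $E$ into *facets*. The open facets are the *chambers*, and those of codimension one are the *panels*. A *root* is an open half-space bounded by a wall. The union of the walls is the set where the piecewise linear function $\log s$ is not locally linear. So the normaliser of $L$ permutes the walls.

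For a rational subspace $H\subseteq E$ put
$$A_H=\{b\in L:\bar b\in H\},\qquad D_H=\bigcap_{b\in A_H}L_b.$$
Write $A_H=\langle b_1\rangle\cdots\langle b_k\rangle M$. Compact subsets of $\bigcap_iL_{b_i}$ have bounded orbits under conjugation by $A_H$. Thus $D_H=\bigcap_iL_{b_i}$ is a Levi subgroup containing $L$. Note that $D_E=L$.

**Lemma 5.1.** *If $\bar b$ lies in the closure of the facet of $\bar a$, then $V\cap P_a\le P_b$. If $H$ is the span of that facet, then $V\cap L_a=V\cap D_H$, and $A_H$ normalises this group.*

*Proof.* For large $k$, the image of $e=a^kb^{-1}$ lies in the facet of $\bar a$. So $s(a^{kn})=s(b^n)s(e^n)$ for $n\ge0$. The subgroup
$$V\cap b^{-n}(V\cap e^{-n}Ve^n)b^n$$
has index at most $s(b^n)s(e^n)$ in $V$. It lies in $V\cap a^{-kn}Va^{kn}$, which has exactly that index. The two groups are therefore equal. Hence $V\cap P_a\le b^{-n}Vb^n$ for all $n\ge0$, which is the first assertion.

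It follows that $V\cap L_a=V\cap L_b$ whenever $\bar b$ lies in the facet of $\bar a$. All such $b$ normalise this group, and they generate $A_H$. This proves the rest. ∎

For a chamber $C$ and $c\in L$ with $\bar c\in C$, Lemma 5.1 gives $V\cap L_c=M$. By (W2), the group
$$B_C:=LU_c=\langle L,\ V\cap P_c\rangle$$
is open in $P_c$ and depends only on $C$. Since $U_c\cap L_c\le M$, we have $B_C\cap B_{-C}=L$. Also $V\subseteq B_CB_{-C}$.

**Lemma 5.2.** *The group $B_C$ is cocompact in $G$. It contains $U_a$ whenever $\bar a\in\overline C$.*

*Proof.* The group $L$ is obtained from $L_c$ by intersecting successively with finitely many groups $L_b$, where $b\in L$. At each stage $b$ normalises the compact open subgroup $M$, so its contraction group there lies in $M$. By Proposition 3.2, each intersection has finite index in the previous one. Hence $B_C$ has finite index in the cocompact subgroup $P_c$.

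Now put $Y=V\cap\overline{U_a}$. The groups $a^nYa^{-n}$ decrease to $\overline{U_a}\cap L_a$, which $L$ normalises. So $a^kYa^{-k}\le c^{-1}Yc$ for large $k$. The element $e=ca^k$ has $\bar e\in C$ and $eYe^{-1}\le Y$. Therefore $Y\le V\cap P_e\le B_C$. Finally, $U_a\subseteq\bigcup_na^{-n}Ya^n$. ∎

Let $\alpha$ be a root with wall $H$, and write $D=D_H$. For $\bar c\in\alpha$ we have $D\cap L_c=L$. Define
$$B_\alpha:=D\cap P_c=L(D\cap U_c).$$
This is independent of $c$, because $A_H$ has bounded orbits on compact subsets of $D$. It is cocompact in $D$ by Proposition 3.2. It lies in $B_C$ for every chamber $C\subseteq\alpha$.

Suppose that $C\subseteq\alpha$ has a panel in $H$, and that $\bar a$ lies in this panel. Then
$$B_C=U_aB_\alpha.\tag{5.1}$$
Indeed, for $\bar c\in C$, Lemma 5.1 gives $V\cap P_c\le V\cap P_a\le U_a(V\cap L_a)\le U_aD$. So $U_a\le B_C\le U_aD$, and $B_C\cap D=B_\alpha$.

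The groups $B_\alpha$ and $B_{-\alpha}$ cannot both equal $L$. Otherwise (5.1) would give $B_C=B_{C'}$ for the chamber $C'$ across the panel. By (W2), $\log s(c^{-1})$ would be given on $C\cup C'$ by the modular function of this one group. It would then be linear across a wall.

**Proposition 5.3.**

1. *$D$ acts continuously on a thick locally finite biregular tree, 2-transitively on its space of ends, and this space is $D/B_\alpha$.*
2. *The elements of $D$ that exchange $B_\alpha$ and $B_{-\alpha}$ by conjugation form one coset $s_HL$. The element $s_H$ normalises $L$ and acts on $E$ as a reflection with fixed hyperplane $H$.*

*Proof.* Put $O=(V\cap D)A_H$, an open subgroup of $D$. Since $A_H$ has bounded conjugation orbits, $O$ has finite orbits on $D/O$. As $D$ is compactly generated, $D/O$ is the vertex set of a connected locally finite $D$-invariant graph $Y$.

*The graph $Y$ is quasi-isometric to a tree.* Choose $c$ generating $L/A_H\cong\mathbb Z$, with $\bar c\in\alpha$. Put $O_\alpha=O\cap B_\alpha=(V\cap B_\alpha)A_H$. Then $cO_\alpha c^{-1}$ has finite index in $O_\alpha$, and
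$$B_\alpha=\Big(\bigcup_{n\ge0}c^{-n}O_\alpha c^n\Big)\rtimes\langle c\rangle.$$
The Bass–Serre tree of this ascending HNN extension is locally finite and regular, with vertex set $B_\alpha/O_\alpha$. The group $B_\alpha$ has finitely many orbits on $Y$, and the base vertices of the two graphs have the same stabiliser. So the orbit map from the tree to $Y$ is a quasi-isometry.

*The action on ends.* Consider the ends $\eta=\lim c^{-n}O$ and $\eta'=\lim c^nO$ of $Y$. The tree shows that $B_\alpha$ fixes $\eta$. It is transitive on the other ends, because the compact group $V\cap B_\alpha$ is transitive on the descendants of the base vertex at each level. The stabiliser of $\eta'$ in $B_\alpha$ is
$$\langle c\rangle\bigcap_{n\ge0}c^nO_\alpha c^{-n}=\langle c\rangle(V\cap D\cap L_c)A_H=L.$$
The same holds for $B_{-\alpha}$ with $\eta$ and $\eta'$ exchanged. Since $B_\alpha$ and $B_{-\alpha}$ are not both $L$, the graph $Y$ has infinitely many ends, and $D$ is 2-transitive on them.

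*The stabilisers.* By (W2), $B_\alpha B_{-\alpha}$ is a neighbourhood of $1$ in $D$. If $pp'$ fixes $\eta$, with $p\in B_\alpha$ and $p'\in B_{-\alpha}$, then $p'\in L$. So $B_\alpha$ is open in the stabiliser $D_\eta$. Being cocompact, it has finite index there. Hence $L$ has finite index in the stabiliser $I$ of the set $\{\eta,\eta'\}$.

Conjugation on the normal core of $L$ in $I$ gives a linear action of $I$ on $E$ with finite image. For $b$ in this core and $y\in I$, the element $b^nyb^{-n}y^{-1}$ has image $n(\bar b-y\bar b)$ in $E$. Therefore
$$y\in L_b\iff y\bar b=\bar b.\tag{5.2}$$
In particular $I$ fixes $H$ pointwise.

We have $\bar b\in\alpha$ exactly when $b^nO\to\eta'$. So an element of $I$ that fixes both ends preserves $\alpha$. Having finite order on $E$, it acts trivially there, and (5.2) puts it in $\bigcap_bL_b=L$. Thus $D_\eta=B_\alpha$ and $[I:L]=2$. The other coset exchanges $\alpha$ and $-\alpha$, so it acts as a reflection. This proves (2).

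*The tree.* The closure of the image of $D$ in $\operatorname{Aut}Y$ is hyperbolic. It is non-amenable, since a $c$-invariant probability measure on the ends is supported on $\{\eta,\eta'\}$. The closure of the image of $B_\alpha$ is amenable and cocompact in it. Now (B1) proves (1). ∎

## 6. The spherical building

Let $N$ be generated by $L$ and all the $s_H$. The computation for (5.2) shows that $W=N/L$ acts faithfully on $E$.

By Proposition 5.3(2), the reflections $s_H$ form a finite generating set of involutions of $W$ that is invariant under conjugation. By Dietzmann's lemma, $W$ is finite. So $W$ is a finite reflection group, and the walls form its reflection arrangement.

Fix a chamber $C$. Put $B=B_C$, and let $S$ be the set of reflections in the walls of $C$. For $w\in W$ we have $wBw^{-1}=B_{wC}$. The group $G^+=\langle B,N\rangle$ contains $V\subseteq B_CB_{-C}$ and is cocompact. It is therefore open of finite index in $G$.

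**Proposition 6.1.** *$(G^+,B,N,S)$ is a Tits system.*

*Proof.* Let $\bar c\in C$ and $y\in N\cap B$. The elements $c^nyc^{-n}y^{-1}$, for $n\ge0$, are bounded. So $y$ fixes $\bar c$, and hence $y\in L$. Thus $B\cap N=L$.

Let $s\in S$ have wall $H$. Let $\alpha\supseteq C$ be the corresponding root, and put $D=D_H$. Write $B=U_aB_\alpha$ as in (5.1). The group $D$ normalises $U_a$, so Proposition 5.3 gives
$$U_aD=B\cup BsB.$$
Also $sBs^{-1}\ne B$, since these groups meet $D$ in $B_{-\alpha}$ and $B_\alpha$.

It remains to prove $sBw\subseteq BwB\cup BswB$. If $wC\subseteq\alpha$, then $B_\alpha\le wBw^{-1}$, so
$$sBw=U_asB_\alpha w\subseteq BswB.$$
Otherwise the first case applies to $w'=sw$, and
$$sBw=sBsw'\subseteq Bw'\cup BsBw'\subseteq BswB\cup BwB.\qquad∎$$

Let $\Delta$ be the associated spherical building; see [1] for the standard theory. Its standard apartment $\Sigma$ is identified with our arrangement, and the stabiliser of a chamber $C'$ of $\Sigma$ is $B_{C'}$. If $\bar a$ lies in a panel on a wall $H$, the chambers of $\Delta$ on this panel form the infinite set $D_H/B_\alpha$. The group $\overline{U_a}$ acts trivially on this set.

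Each group $B\cup BsB$ is compact modulo $B$. Every standard parabolic subgroup is a finite product of these groups and $B$, so it is closed. Thus the vertex sets of $\Delta$ are compact, Hausdorff and totally disconnected, and the set of chambers is closed in their product.

Decompose into irreducible factors:
$$W=W_1\times\dots\times W_m,\qquad \Delta=\Delta_1\times\dots\times\Delta_m,\qquad E=E_0\oplus E_1\oplus\dots\oplus E_m.$$
Here $E_0$ is the fixed space of $W$. We now obtain root groups from contraction groups, an idea also used in [7].

**Lemma 6.2.** *For each root $\alpha$ there is a closed subgroup $R_\alpha$ such that:*

- *$R_\alpha L=B_\alpha$;*
- *$R_\alpha\le\overline{U_c}$ for some $c\in L$;*
- *$R_\alpha$ fixes every chamber of $\Delta$ on every panel of $\Sigma$ interior to $\alpha$.*

*Proof.* Choose $a_1,\dots,a_k\in L$, with $k\ge1$, whose images lie in $\alpha$ and meet every panel interior to $\alpha$. Put $R_0=B_\alpha$ and $R_j=R_{j-1}\cap\overline{U_{a_j}}$. These groups are closed and normalised by $L$.

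We have $B_\alpha\le P_{a_j}$ and $B_\alpha\cap L_{a_j}=L$. So (W1) gives $R_{j-1}\subseteq R_jL$. Take $R_\alpha=R_k$. ∎

The group $R_\alpha$ fixes all chambers of $\alpha$. On a boundary panel of $\alpha$, it is transitive on the chambers outside $\alpha$.

If $\alpha$ belongs to $\Delta_i$, then $R_\alpha$ acts trivially on $\Delta_j$ for $j\ne i$. Indeed, it fixes an apartment of $\Delta_j$ and all chambers adjacent to that apartment, so Tits' rigidity theorem [1, §5.9] applies.

**Proposition 6.3.** *Each $\Delta_i$ is the boundary of a space $X_i$ as in Theorem A. The action of $G^+$ on $\Delta_i$ comes from a continuous homomorphism $\varphi_i:G^+\to\operatorname{Aut}X_i$.*

*Proof.* If $\Delta_i$ has rank at least 2, the groups $R_\alpha$ show that it is Moufang, and they induce its full root groups. Then (B2) gives $X_i$ and $\varphi_i$.

If $\Delta_i$ has rank 1, with wall $H$, then $\Delta_i=D_H/B_\alpha$. Let $X_i$ be the tree of Proposition 5.3. With $a$ as in (5.1), the group $G^+$ is generated by $U_a$, by $D_H$, and by the groups $D_{H'}=\langle L,R_\beta,R_{-\beta}\rangle$ for the other walls $H'$. The groups $U_a$ and $R_{\pm\beta}$ act trivially on $\Delta_i$. So $G^+$ and $D_H$ induce the same group on $\Delta_i$, and this defines $\varphi_i$.

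In both cases $\operatorname{Aut}X_i$ acts faithfully and continuously on $\Delta_i$. Hence $\varphi_i$ has closed graph. A homomorphism of Polish groups with closed graph is continuous. ∎

## 7. Proof of Theorem A

Put $X=X_1\times\dots\times X_m$ and $\varphi=(\varphi_i)$. Let $\mathbb A\subseteq X$ be the apartment with boundary $\Sigma$. Let $G^0$ be the type-preserving subgroup of $G^+$, which is open, normal and of finite index.

An open normal subgroup contains all contraction groups, so $G^0$ contains every $R_\alpha$. By (B2) and (B3), the closure of the group generated by the $\varphi(R_\alpha)$ is strongly transitive on $X$.

Put $A_0=A_{E_0}$. Its elements have scale 1, so they normalise $V$. The group $G^+$ is generated by $V$, $L$ and the $D_H$. Hence
$$G^+\le L_b\qquad\text{for all }b\in A_0.\tag{7.1}$$

**Step 1: for $x\in\mathbb A$, the group $A_0$ is cocompact in the stabiliser $G^+_x$.**

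The group $L$ fixes $\Sigma$ pointwise, so it acts on $\mathbb A$ by translations. This gives a $W$-equivariant linear map $\tau$ from $E$ to the translation space of $\mathbb A$.

Each component $\tau_i$ is non-zero. Indeed, some $R_\alpha\le\overline{U_c}$ acts non-trivially on $X_i$. So $\varphi_i(c)$ has a non-trivial contraction group and cannot fix a point.

The translation spaces of the factors are pairwise non-isomorphic, non-trivial irreducible $W$-modules, of dimensions $\dim E_i$. Hence $\tau$ is onto, with kernel $E_0$. Thus $A_0$ fixes $\mathbb A$ pointwise, and $L/A_0$ acts as a lattice of translations.

The chambers of $\Delta$ opposite $C$ form the $B$-orbit of $-C$. This orbit is open because $V\subseteq B_CB_{-C}$. It is therefore homeomorphic to $B/L$.

Write $G^+=FB$ with $F$ compact. Suppose that $fp$ fixes $x$, with $f\in F$ and $p\in B$. Then $\varphi(p)$ lies in a fixed compact subset of the stabiliser of $C$ in $\prod_i\operatorname{Aut}X_i$. So $p(-C)$ lies in a fixed compact set of chambers opposite $C$. Hence $p=f'l$, with $f'$ in a fixed compact set and $l\in L$. Now $\tau(\bar l)$ is bounded, so $l$ lies in one of finitely many cosets of $A_0$. This proves Step 1.

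**Step 2: the map $b\mapsto\bar b$ on $A_0$ extends to a continuous homomorphism $\chi:G^0\to E_0$.**

Let $x\in\mathbb A$. By Step 1, the open subgroup $O_x=(V\cap G^0_x)A_0$ has finite index in $G^0_x$. It carries the homomorphism $\psi(vb)=\bar b$. Let $\chi_x:G^0_x\to E_0$ be the transfer of $\psi$, divided by the index.

Let $b\in A_0$ lie in the normal core of $O_x$, and let $y\in G^0_x$. By (7.1), the elements $yb^ny^{-1}b^{-n}$ are bounded, so $\psi(yby^{-1})=\psi(b)$. Thus $\chi_x(b)=\bar b$. Taking powers gives the same for all $b\in A_0$.

The $\chi_x$ agree on the intersections of their domains, since $A_0$ is cocompact in each. A closed chamber of $\mathbb A$ is a strict fundamental domain for $G^0$ on the simply connected complex $X$. So $G^0$ is the direct limit of the stabilisers of the faces of this chamber [3, II.12]. The $\chi_x$ therefore extend to $\chi$, which is continuous because it is continuous on an open subgroup.

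**Step 3: a normal subgroup acting properly.**

Let $G_1$ be the normal core of $G^0$ in $G$. Let $G_2$ be the common kernel of the characters of $G_1$. Then $G_2$ is open and normal in $G$, and $G/G_2$ is virtually $\mathbb Z^n$ for some $n$.

By Steps 1 and 2, $\chi$ is a proper map on $G^0_x$. It vanishes on $G_2$, so $G_2\cap G^0_x$ is compact. Hence $G_2$ acts properly on $X$. Its image is closed and contains all the $\varphi(R_\alpha)$, so the action is strongly transitive.

**Step 4: extending the action to $G$.**

By strong transitivity and thickness, the stabiliser in $G_2$ of a chamber fixes exactly that closed chamber. Hence the stabiliser of any cell fixes exactly that closed cell.

Every compact subgroup of $G_2$ fixes a point of the CAT(0) space $X$, and hence a vertex. So the vertices of $X$ correspond bijectively to the maximal compact subgroups of $G_2$. Fixed sets are connected subcomplexes. Thus two distinct vertices are adjacent if and only if their common stabiliser fixes no third vertex.

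Conjugation on $G_2$ therefore gives an action of $G$ on the 1-skeleton of $X$. It agrees with $\varphi$ on $G_1$, so it is continuous.

This 1-skeleton is the Cartesian product of the 1-skeleta of the $X_i$. These graphs are prime for the Cartesian product: a tree has no 4-cycle, and in the other factors any two edges are linked by a chain of triangles. An automorphism of a finite product of connected prime graphs is a permutation of the factors combined with isomorphisms between them [14].

Buildings are flag complexes, so these isomorphisms are simplicial. Normalise the chambers of each $X_i$ to have diameter 1. Then $G$ acts on $X$ by isometries.

Finally, the virtually abelian group $G/G_2$ acts properly and cocompactly by isometries on $\mathbb R^n$. Since $G_2$ acts properly and cocompactly on $X$, the diagonal action of $G$ on $\mathbb R^n\times X$ is proper and cocompact. ∎

## 8. Proofs of the corollaries

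*Corollary B.* Replace $G$ by its closure in $\operatorname{Aut}\Gamma$, which has the same orbits on pairs. Theorem A and the Švarc–Milnor lemma give an equivariant quasi-isometry from $\Gamma$ onto a uniformly discrete, coarsely dense orbit in $\mathbb R^n\times X$. Its fibres have constant finite size.

A vertex stabiliser of $\Gamma$ is commensurable with the stabiliser $I$ in $G_2$ of a chamber of $\mathbb A$. By strong transitivity, each $I$-orbit meets the flat $\mathbb R^n\times\mathbb A$ exactly once. The resulting retraction onto the flat is 1-Lipschitz and preserves distances from points of that chamber. So the $I$-orbits on our discrete orbit correspond to a uniformly discrete, coarsely dense subset of $\mathbb R^\rho$. A ball of radius $t$ contains $\Theta(t^\rho)$ of its points. ∎

*Corollary C.* A group acting continuously, properly and cocompactly on a simply connected proper geodesic space is compactly presented [9, Chapter 8]. This gives (1).

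If $m\ge1$, then $G$ contains a closed subgroup $D_H$, which is non-amenable by the proof of Proposition 5.3. If $m=0$, then $G_2$ is compact. This gives (2).

In (3), $G$ cannot be discrete and virtually abelian, so $G_2=G$. Then $m\ge1$ and the action on $X$ is faithful. The kernel of the action on $X_2\times\dots\times X_m$ contains a non-trivial group $R_\alpha$, so $m=1$. If $X_1$ is a tree, $G$ is closed and 2-transitive on its ends. Otherwise $G$ contains the closed normal subgroup in (B2), and so equals it. ∎
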